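\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Leb}{Leb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}

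\begin{document}

\title[The Young diagram of a random walk]{Monotone restrictions and the Young diagram of a random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue for random walks of the limit shape theorem of Logan--Shepp and Vershik--Kerov. Consider $n$ steps of a walk with mean zero and finite positive variance, and let $G_k(n)$ be the largest number of terms covered by $k$ non-decreasing subsequences. This is the number of cells in the first $k$ rows of the Robinson--Schensted diagram. Let $\sigma^2=\frac12\log\log n$ and let $\Phi$ be the standard normal distribution function. We show that $G_k(n)/n\to\Phi(x)$ in probability, where $k\sim\sqrt n\,e^{x\sigma}$ if the steps have a density and $k\sim\sqrt{n/\log n}\,e^{x\sigma}$ if they are integers. In particular, no rescaling of the axes produces a limit shape of positive area, and the walk is a union of $o(\sqrt n)$ monotone subsequences.

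The same Gaussian law governs the time that Brownian motion spends near $k$ non-decreasing functions. As a consequence, almost surely, there is a set of times of full measure inside which every monotone restriction of Brownian motion has an image of measure zero.
\end{abstract}

\maketitle

\section{Introduction}

For real numbers $S_1,\dots,S_n$ let $G_k(n)$ be the largest size of a union of $k$ subsets of $\{1,\dots,n\}$ on each of which $S$ is non-decreasing. By Greene's theorem \cite{G},
\[G_k(n)=\lambda_1+\dots+\lambda_k,\]
where $\lambda_1\geq\lambda_2\geq\cdots$ are the row lengths of the Young diagram that the Robinson--Schensted algorithm assigns to the sequence. So the first row measures the largest monotone restriction, and the whole diagram tells how the sequence breaks into monotone restrictions. For independent terms the diagram was found in 1977, see \cite{LS,VK}.

\begin{theorem*}[Logan--Shepp, Vershik--Kerov]
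If the $S_i$ are i.i.d.\ and non-atomic, then the diagram, scaled by $n^{-1/2}$, converges in probability to an explicit deterministic region of area one.
\end{theorem*}

Angel, Balka, M\'ath\'e and Peres \cite{ABMP} showed that Brownian motion is monotone on no set of upper Minkowski dimension greater than $1/2$. Its discrete counterpart, due to Angel, Balka and Peres \cite{ABP}, is that $\lambda_1=n^{1/2+o(1)}$ for a centered random walk of finite variance. The exponent is the same as for independent terms, which suggests the following problem.

\begin{question*} What is the limit shape of the Young diagram of a random walk? \end{question*}

The answer is of a different kind from the classical one. The diagram becomes deterministic only when its rows are indexed on a logarithmic scale, and the limit is Gaussian. Let $\Phi$ be the standard normal distribution function and let
\[\sigma(v)=\sqrt{\tfrac12\log\log v}.\]
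A random variable $X$ satisfies \emph{Cram\'er's condition} if $\limsup_{|u|\to\infty}|\E e^{iuX}|<1$. This holds whenever $X$ has a density.

\begin{theorem}\label{t:walk}
Let $S$ be a random walk whose i.i.d.\ steps have mean zero and finite positive variance, and let $x\in\R$. Assume that either
\begin{enumerate}
\item the steps satisfy Cram\'er's condition and $k=\sqrt n\,e^{(x+o(1))\sigma(n)}$, or
\item the steps are integers and $k=\sqrt{n/\log n}\;e^{(x+o(1))\sigma(n)}$.
\end{enumerate}
Then
\[\frac{\lambda_1+\dots+\lambda_k}{n}\to\Phi(x)\quad\text{in probability as }n\to\infty.\]
\end{theorem}

For example, the number of non-decreasing subsequences needed to cover $99\%$ of a simple random walk is $\sqrt n\,(\log n)^{-1/2+o(1)}$. Both parts of the next corollary fail for i.i.d.\ non-atomic terms.

\begin{corollary}\label{c:walk}
For the walks of Theorem~\ref{t:walk}, with probability tending to one,
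\begin{enumerate}
\item the largest rectangle in the diagram has area $\max_k k\lambda_k=o(n)$;
\item the sequence $S_1,\dots,S_n$ is a union of $o(\sqrt n)$ monotone subsequences.
\end{enumerate}
\end{corollary}

We turn to a standard linear Brownian motion $B$. An \emph{$r$-tube} is a set $\{(t,y):|y-h(t)|\leq r\}$, where $h\colon[0,1]\to\R$ is non-decreasing. Let $C_r(k)$ be the supremum, over all choices of $k$ such tubes, of the Lebesgue measure of the set of $t\in[0,1]$ for which $(t,B(t))$ lies in one of them.

\begin{theorem}\label{t:BM}
Let $x\in\R$ and $k=r^{-1}(\log(1/r))^{-1/2}e^{(x+o(1))\sigma(1/r)}$. Then $C_r(k)\to\Phi(x)$ in probability as $r\to0$.
\end{theorem}

Brownian motion is non-decreasing on its record times and maps them onto an interval. Theorem~\ref{t:BM} shows that removing a single null set destroys all examples of this kind at once.

\begin{corollary}\label{c:BM}
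Almost surely, there is a set $F\subset[0,1]$ of measure one with the following property. If $A\subset F$ and $B|_A$ is monotone, then $B(A)$ has Lebesgue measure zero.
\end{corollary}

Theorem~\ref{t:walk} locates all but $o(n)$ cells of the diagram. It gives no new estimate for the first row, and it leaves the following problem open.

\begin{question}
What is the order of $\lambda_k$ when $k=\sqrt n/(\log n)^a$, where $a$ is fixed and $k$ lies outside the window of Theorem~\ref{t:walk}?
\end{question}

\section{Related work and a general statement}\label{s:rel}

Kahane and Katznelson \cite{KK} and M\'ath\'e \cite{M} proved that each continuous function on $[0,1]$ has bounded variation on some set of Hausdorff dimension $1/2$. Balka and Peres \cite{BP} proved that Brownian motion admits no larger Hausdorff dimension, and \cite{ABMP} extended this to Minkowski dimension. For simple random walk, \cite{ABP} also gives $\E\lambda_1\geq c\sqrt n\log n$. Pemantle and Peres \cite{PP} showed that very heavy tails change the exponent of $\lambda_1$. All these results concern a single restriction.

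Mendon\c{c}a, Schawe and Hartmann \cite{MSH} noticed in simulations that $\lambda_1$ resembles the largest part of a uniform partition of $n$. Corollary~\ref{c:walk} shows that the resemblance does not extend to the diagrams. Limit shapes on the scale $\sqrt n$ are known for uniform random words (Biane \cite{Bi}) and for points sampled from a planar density (Sj\"ostrand \cite{Sj}). For singular measures, Dubach \cite{D} described the rows of linear size.

Our theorems follow from one construction, that of a random monotone restriction which is spread over the whole Brownian graph.

\begin{definition}
A \emph{box} is a rectangle $R=[s,t]\times[h,h+r]$ with $B(s)\leq h$ and $B(t)\leq h$. Its \emph{mass} is $\mu(R)=\Leb\{v:(v,B(v))\in R\}$. A \emph{chain} is a finite, possibly empty, family of boxes such that, of any two, one lies strictly to the right of and strictly above the other.
\end{definition}

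\begin{theorem}\label{t:chain}
For every small $r>0$ one can construct from $B|_{[0,1]}$ a finite family $\cB$ of non-overlapping boxes $[s,t]\times[kr,(k+1)r]$, where $[s,t]\subset[0,1]$ and $k\in\Z$, and a probability distribution on the chains in $\cB$, such that the following hold as $r\to0$, with $\sigma=\sigma(1/r)$.
\begin{enumerate}
\item Each $R\in\cB$ has mass $r^2\log(1/r)\,e^{o(\sigma)}$, with a deterministic bound on the error.
\item Let $p(t)$ be the probability, given $B$, that the random chain covers $(t,B(t))$. If $U$ is uniform on $[0,1]$ and independent of $B$, then
\[\frac1\sigma\log\frac{p(U)}{r\sqrt{\log(1/r)}}\]
converges in law to a standard normal variable. Here $\log0=-\infty$.
\end{enumerate}
\end{theorem}

Independent samples of the chain give the lower bounds in Theorems~\ref{t:walk} and~\ref{t:BM}. The upper bounds come from the same construction for $-B$, because an increasing and a decreasing set hardly meet. This pairing of random chains with random antichains is motivated by the entropy splitting theorem of \cite{CKLMS}, which we do not use.

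The chains follow the lines of a flow that moves up and to the right. Sj\"ostrand \cite{Sj} describes unions of monotone subsequences by level curves in a similar way. We refine the flow scale by scale, and at each scale it has to be adjusted to the fluctuations of local time. The adjustment solves a Poisson equation with white noise data, as in the approach of \cite{CLPS,AST} to the matching problem of Ajtai, Koml\'os and Tusn\'ady \cite{AKT}. Its cost is a Neumann energy. We add a divergence-free field that steers the flow towards high local time, and the gain is the corresponding Dirichlet energy. These two logarithmic terms cancel, and a martingale remains. The $j$th scale contributes a variance of order $1/j$, which explains the iterated logarithm.

Section~\ref{s:one} treats one refinement and Section~\ref{s:tree} iterates it. Theorem~\ref{t:chain} is proved in Section~\ref{s:chain}. It is applied to Brownian motion in Section~\ref{s:BM} and to random walks in Section~\ref{s:walk}.

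\section{Preliminaries}\label{s:pre}

In Sections~\ref{s:pre}--\ref{s:chain}, the constants $C$ and those implicit in $O(\cdot)$ and $\asymp$ are absolute, unless a subscript shows otherwise. We abbreviate ``with probability tending to one'' to w.h.p.

Let $L^y_t$ be the local time of $B$, normalized as an occupation density. For a box $R=[s,t]\times[h,h+r]$ put $Z_R(y)=L^{h+y}_t-L^{h+y}_s$ and
\[r(R)=r,\qquad\ell(R)=Z_R(0),\qquad\ell^+(R)=Z_R(r),\qquad K(R)=\ell(R)/r.\]
Then $\mu(R)=\int_0^rZ_R$. The \emph{content} of $R$ is the path obtained from $B|_{[s,t]}-h$ by deleting the time spent outside $[0,r]$. It determines $Z_R$. Let $\P_{\ell,r}$ be the law of the content of $[0,t]\times[0,r]$, where $t$ is the time at which $L^0$ reaches $\ell$.

The \emph{$M\times N$ subdivision} of $R$ is defined as follows. Cut $[s,t]$ at the times when $L^h$ has gained $i\ell(R)/M$, for $0<i<M$. This gives $M$ boxes, the \emph{columns}. Then cut each column into $N$ boxes of equal height, the \emph{children} of $R$. The child $(i,k)$ is the $k$th from the bottom in the $i$th column.

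The next lemma collects classical facts. The first is the Ray--Knight theorem, see \cite[Chapter~XI, \S\S1--2]{RY}. The others hold because the excursions above and below a level, indexed by local time, form independent Poisson processes, see \cite[Chapter~XII]{RY} and \cite{W}.

\begin{lemma}\label{l:RK}
Let the content of $R$ have law $\P_{\ell,r}$.
\begin{enumerate}
\item The process $Z=Z_R$ solves $dZ=2\sqrt Z\,dW$ with $Z(0)=\ell$, where $W$ is a Brownian motion. If $r=1$, then the density of $\ell^+(R)$ on $(0,\infty)$ is
\[\Pi(\ell,v)=\tfrac12\sqrt{\ell/v}\;e^{-(\ell+v)/2}I_1(\sqrt{\ell v}),\]
where $I_1$ is the modified Bessel function.
\item The contents of the columns are independent with law $\P_{\ell/M,r}$.
\item Given the content of the part of $R$ below height $y$, the content of the part above has law $\P_{Z(y),r-y}$.
\end{enumerate}
\end{lemma}

Since $I_1(v)\asymp v^{-1/2}e^v$ for $v\geq1/2$, we have
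\begin{equation}\label{eq:dens}
\Pi(\ell,v)\asymp\ell^{-1/2}\exp\bigl(-(\sqrt v-\sqrt\ell)^2/2\bigr)\qquad\text{if }\ell\geq1\text{ and }\ell/2\leq v\leq2\ell.
\end{equation}

The \emph{skeleton} of a subdivision is the table of the values $(\ell,\ell^+)$ of the children, and its \emph{array} is the table of their values $(\ell,\ell^+,\mu)$. Parts (2) and (3) of Lemma~\ref{l:RK} give two branching properties.
\begin{itemize}
\item[(B1)] Given the skeleton, the contents of the children are independent. Each has the law $\P_{\ell,r}$ with its own $\ell$ and $r$, conditioned on its value of $\ell^+$.
\item[(B2)] Given the array, the same holds with conditioning on $(\ell^+,\mu)$.
\end{itemize}
The skeleton determines $\ell^+(R)$ and the array determines $\mu(R)$. So (B1) and (B2) remain true when $R$ itself is conditioned in the corresponding way, and they can be iterated.

\section{Flows through a single box}\label{s:one}

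Here we carry out one step of the refinement. Throughout the section $N$ is large, $|M-N|\leq1$, and $R$ is a box with $K=K(R)\geq N^{40}$. We use its $M\times N$ subdivision and put
\[\eps^2=\frac{4M}{NK},\qquad\text{so that}\qquad\eps\leq3N^{-20}.\]
For a table $F=(F_{ik})$ indexed by the children, $\av F$ denotes its average. If $R_i$ is the $i$th column, let $z_i(y)=(M/\ell)Z_{R_i}(yr/N)$ for $0\leq y\leq N$. Thus $z_i(0)=1$. Define
\begin{gather*}
\xi_{ik}=z_i(k)-z_i(k-1),\qquad\bar z_{ik}=\tfrac12\bigl(z_i(k-1)+z_i(k)\bigr),\qquad m_{ik}=\int_{k-1}^kz_i,\\
\zeta=m-\bar z,\qquad\Gamma=\ell^+/\ell=1+N\av\xi,\qquad
\phi_{ik}=\frac{i-1/2}{M}-\frac12,\qquad\psi_{ik}=\frac{k-1/2}{N}-\frac12.
\end{gather*}
The child $(i,k)$ has mass $\ell r\,m_{ik}/(MN)$.

\subsection{The corrector}

Let $c_0=1$ and $s_0=0$. For $0<p<M$ let $c_p(t)=\sqrt2\cos(\pi pt/M)$ and $s_p(t)=\sqrt2\sin(\pi pt/M)$. For $0\leq p<M$ put $d_p=2\sin(\pi p/2M)$ and $\rho_p=\cos(\pi p/2M)$. Then
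\begin{equation}\label{eq:trig}
s_p(t+\tfrac12)-s_p(t-\tfrac12)=d_pc_p(t),\qquad s_p(t+\tfrac12)+s_p(t-\tfrac12)=2\rho_ps_p(t).
\end{equation}
For the uniform measure on $\{\frac12,\dots,M-\frac12\}$, the $c_p$ form an orthonormal basis, the $s_p$ with $p>0$ are orthonormal, and $c_p\perp s_p$. Define $c'_q,s'_q,d'_q,\rho'_q$ in the same way with $N$ in place of $M$. Sums over $(p,q)$ omit $(0,0)$. Let
\[\omega_{pq}=d_p^2+d_q'^2\asymp\frac{p^2+q^2}{N^2},\qquad
\cE=\cE(R)=\frac{\eps^2}{MN}\sum_{p,q}\frac1{\omega_{pq}}\asymp\frac{\log N}{K}.\]
We will also use that $\sum\omega_{pq}^{-1/2}=O(N^2)$ and $\sum\omega_{pq}^{-2}=O(N^4)$. The cosine and sine coefficients of $\xi$ are
\[A_{pq}=\av{\xi_{ik}\,c_p(i-\tfrac12)c'_q(k-\tfrac12)},\qquad D_{pq}=\av{\xi_{ik}\,s_p(i-\tfrac12)s'_q(k-\tfrac12)}.\]
The \emph{corrector} is the pair of functions
\begin{align*}
f_{ik}&=-\sum_{p,q}\frac{d_pA_{pq}+d'_qD_{pq}}{\omega_{pq}}\,s_p(i)\,c'_q(k-\tfrac12)&&(0\leq i\leq M,\ 1\leq k\leq N),\\
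g_{ik}&=-\sum_{p,q}\frac{d'_qA_{pq}-d_pD_{pq}}{\omega_{pq}}\,c_p(i-\tfrac12)\,s'_q(k)&&(1\leq i\leq M,\ 0\leq k\leq N).
\end{align*}
They live on the vertical and on the horizontal edges of the subdivision, respectively. We have $f_{0k}=f_{Mk}=g_{i0}=g_{iN}=0$, and \eqref{eq:trig} gives
\begin{equation}\label{eq:div}
(f_{ik}-f_{i-1,k})+(g_{ik}-g_{i,k-1})=\av\xi-\xi_{ik},\qquad\av{(f_{ik}-f_{i-1,k})^2}\leq4\av{\xi^2}.
\end{equation}
Write $f=f^A+f^D$ and $g=g^A+g^D$, according to the coefficients involved. Let $\bar f_{ik}=(f_{i-1,k}+f_{ik})/2$ and $\bar g_{ik}=(g_{i,k-1}+g_{ik})/2$, and use the same notation for the four parts.

The field $(f^D,g^D)$ is divergence-free, so it is not needed for \eqref{eq:div}. Its purpose is to be correlated with the local time. Summation by parts gives
\[\sum_k\bar z_{ik}\,d'_qc'_q(k-\tfrac12)=-\rho'_q\sum_k\xi_{ik}\,s'_q(k-\tfrac12),\]
and therefore
\begin{equation}\label{eq:gain}
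\av{\bar z\bar f^D}=\av{(\bar z-1)\bar f^D}=\sum_{p,q}\frac{\rho_p\rho'_q}{\omega_{pq}}D_{pq}^2.
\end{equation}

Note that $c_p(M-t)=(-1)^pc_p(t)$ and $s_p(M-t)=-(-1)^ps_p(t)$. Hence, when the order of the columns is reversed,
\begin{equation}\label{eq:rev}
\bar f^D,\ \bar g^A\text{ are reversed, while }\bar f^A,\ \bar g^D\text{ are reversed and change sign.}
\end{equation}

\begin{definition}
The box $R$ is \emph{regular} if $|z_i(k)-z_i(k')|\leq\eps N^{1/4}|k-k'|^{1/2}$ for all $i$ and all integers $0\leq k,k'\leq N$, and $f^A,f^D,g^A,g^D$ are bounded by $\eps N^{1/4}$ in absolute value. It is \emph{tame} if in addition $|\zeta_{ik}|\leq\eps N^{1/4}$ for all $i,k$. Define $T=T(R)$ by
\begin{align*}
\eps^2T={}&|\av{\bar f^2}-\cE|+|\av{\bar g^2}-\cE|+|\av{\bar z\bar f^D}-\cE|+\one_{\{M=N\}}|\av{\bar f\bar g}|\\
&+\av{\xi^2}+\av{\zeta^2}+(\Gamma-1)^2+\av{m-1}^2\\
&+\sum_{F\in\{\bar f,\bar g,\bar f^D\}}\bigl(|\av{F\zeta}|+\av F^2+\av{F\phi}^2+\av{F\psi}^2\bigr).
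\end{align*}
\end{definition}

Regularity depends only on the skeleton, while tameness and $T$ depend only on the array. Regularity and tameness are invariant under reversal of the columns.

\begin{lemma}\label{l:T}
Under $\P_{\ell,r}$ we have $\P(R\text{ is not tame})\leq CN^{-300}$ and $\E T\leq C$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:RK} we have $dz_i=\eps\sqrt{z_i}\,dW_i$ with independent Brownian motions $W_i$. The Burkholder--Davis--Gundy inequality and $|\sqrt z-1|\leq|z-1|$ give, for every $\beta\geq2$ and $y\leq N$,
\[\|z_i(y)-1\|_\beta\leq C_\beta\eps\sqrt N,\qquad\|z_i(y)-1-\eps W_i(y)\|_\beta\leq C_\beta\eps^2N.\]
Replace $z_i$ by $1+\eps W_i$. This changes each entry of $\xi$, $\zeta$, $m$ and of the four parts of the corrector by at most $C_\beta\eps^2N^3$ in $L^\beta$. After the replacement, the $\xi_{ik}$ are independent centered Gaussians of variance $\eps^2$, and so are the $\zeta_{ik}$ with variance $\eps^2/12$. The entries of the four parts of the corrector are centered Gaussians of variance $O(\eps^2\log N)$. Markov's inequality with a large $\beta$ proves the first claim.

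The replacement changes $\eps^2T$ by $O(\eps^3N^4)=O(\eps^2)$ in $L^1$, so it remains to bound $\E T$ in the Gaussian case. Now $A_{pq}$ and $D_{pq}$ have variance $\eps^2/(MN)$, except that $D_{pq}=0$ if $pq=0$. For each $(p,q)$ they are uncorrelated, since $c_p\perp s_p$. Thus
\[\E\av{\bar f^2}=\frac{\eps^2}{MN}\sum_{p>0,\,q\geq0}\frac{\rho_p^2}{\omega_{pq}},\qquad
\E\av{\bar z\bar f^D}=\frac{\eps^2}{MN}\sum_{p,q>0}\frac{\rho_p\rho'_q}{\omega_{pq}},\]
and similarly for $\bar g$. We have $1-\rho_p,\,1-\rho'_q\leq\omega_{pq}$ and $\sum_{pq=0}\omega_{pq}^{-1}=O(N^2)$. So the three means equal $\cE+O(\eps^2)$.

By \eqref{eq:rev}, $\E\av{\bar f^A\bar g^A}=\E\av{\bar f^D\bar g^D}=0$. If $M=N$, then transposing $\xi$ turns $\bar f^A$ into the transpose of $\bar g^A$, and $\bar g^D$ into the transpose of $-\bar f^D$. Hence $\E\av{\bar f^A\bar g^D}=-\E\av{\bar g^A\bar f^D}$, and $\E\av{\bar f\bar g}=0$.

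Each of the four quadratic forms just considered can be written as $\av{P\xi\cdot P'\xi}$. Here $P$ and $P'$ are sums of at most two operators whose singular values are dominated by the numbers $\omega_{pq}^{-1/2}$. By H\"older's inequality for Schatten norms, the variance of such a form is at most
\[2\Bigl(\frac{\eps^2}{MN}\Bigr)^2\|P^*P'\|_{\mathrm{HS}}^2\leq\frac{C\eps^4}{N^4}\sum_{p,q}\omega_{pq}^{-2}\leq C\eps^4.\]
This settles the first line in the definition of $T$. The terms of the second line have mean $O(\eps^2)$, where for the last two we use the independence of the columns.

Finally, let $F\in\{\bar f,\bar g,\bar f^D\}$. The map $\xi\mapsto F$ has norm $O(N)$, so $\av F$, $\av{F\phi}$ and $\av{F\psi}$ have variance $O(\eps^2)$. Moreover, $F$ has an orthonormal expansion whose coefficients have $L^2$ norm $O(\eps N^{-1}\omega_{pq}^{-1/2})$, and the corresponding coefficients of $\zeta$ have $L^2$ norm $O(\eps/N)$. Therefore $\E|\av{F\zeta}|\leq C\eps^2N^{-2}\sum\omega_{pq}^{-1/2}\leq C\eps^2$.
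\end{proof}

\subsection{Refining a flow}

\begin{definition}
A \emph{load} on a box consists of positive numbers $a_0,a_1,b_0,b_1$ with $a_0+b_0=a_1+b_1$. They represent the fluxes through the left, right, bottom and top sides. For a loaded box put
\begin{gather*}
a=\frac{a_0+a_1}2,\qquad b=\frac{b_0+b_1}2,\qquad w=a+b,\qquad\theta=\frac ab,\qquad\alpha=\frac{a_1-a_0}a,\\
X=\log\frac ar,\qquad Y=\log\frac{\mu}{br}.
\end{gather*}
\end{definition}

Let $R$ be regular and loaded. Define fluxes through the vertical and horizontal edges of the subdivision by
\begin{align*}
H_{ik}&=\frac1N\Bigl(a_0+\frac iM(a_1-a_0)\Bigr)+\frac{b_1}{M\Gamma}f_{ik},\\
V_{ik}&=\frac1M\Bigl(b_0+\frac kN(b_1-b_0)\Bigr)+\frac{b_1}{M\Gamma}\Bigl(z_i(k)-1-\frac kN(\Gamma-1)+g_{ik}\Bigr).
\end{align*}
By \eqref{eq:div} we have $H_{i-1,k}+V_{i,k-1}=H_{ik}+V_{ik}$. We give the child $(i,k)$ the load $(H_{i-1,k},H_{ik},V_{i,k-1},V_{ik})$. On the boundary of $R$,
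\begin{equation}\label{eq:bdry}
H_{0k}=\frac{a_0}N,\qquad H_{Mk}=\frac{a_1}N,\qquad V_{i0}=\frac{b_0}M,\qquad V_{iN}=\frac{b_1z_i(N)}{M\Gamma}.
\end{equation}
So the flux is proportional to length on the vertical sides of $R$, and to local time on the horizontal ones.

Primes will denote quantities of a child. Put $\Delta X=X'-X$ and $\Delta Y=Y'-Y$. Let $\nu=m/\av m$, so that $\av{\nu F}$ is the average of $F$ over the children, weighted by mass.

\begin{lemma}\label{l:step}
Let $R$ be regular and loaded, with $1\leq\theta\leq1+11/N$ and $|\alpha|\leq\sqrt{N/K}$.
\begin{enumerate}
\item All $H_{ik}$ and $V_{ik}$ equal $(1+O(1/N))a/N$, so they are positive. For every child,
\[K'=K(1+O(1/N)),\qquad\theta'=\theta\,\frac MN\,(1+O(N\eps)),\qquad|\alpha'|\leq CN^{1/4}K'^{-1/2}.\]
\item Suppose that $R$ is tame, and let $\delta=\eps^2(1+T)+\alpha^2$. Then $\Delta X,\Delta Y=O(N\eps)$ and $\av{\nu\alpha'^2}\leq C\delta$. Moreover,
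\begin{align*}
\av{\nu\Delta X}&=\chi+\cE/2+O(\delta),&\av{\nu(\Delta X)^2}&=\cE+O(\delta),\\
\av{\nu\Delta Y}&=\cE/2+O(\delta),&\av{\nu(\Delta Y)^2}&=\cE+O(\delta),
\end{align*}
where $\chi$ changes sign when the columns are reversed and the load of $R$ is kept. If $M=N$, then also $\av{\nu\Delta X\Delta Y}=O(\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quantities $\alpha$, $z_i(k)-1$, $\Gamma-1$, $f$, $g$ are all $O(N\eps)$, and $b_1-b_0=-\theta\alpha b$. Let $\kappa=Nb_1/(M\Gamma a)=1+O(1/N)$. From the definitions,
\begin{align}
Na'/a&=1+x,\qquad\text{where }x=\alpha\phi+\kappa\bar f,\notag\\
Mb'/b&=\bar z+\bar g-\theta\alpha\psi-(\psi+\tfrac12)(\Gamma-1)+O(N^2\eps^2),\label{eq:b}\\
(1+x)\alpha'&=\alpha/M+\kappa(f_{ik}-f_{i-1,k}).\notag
\end{align}
Also $K'=K z_i(k-1)N/M$. These formulas and those for $H$ and $V$ give (1). With \eqref{eq:div} they give the bound on $\av{\nu\alpha'^2}$, since $\nu=1+O(N\eps)$ when $R$ is tame.

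Let $R$ be tame and define $y$ by $1+y=Mb'/(b\nu)$. Then $\Delta X=\log(1+x)$ and $\Delta Y=-\log(1+y)$. As $m=\bar z+\zeta$, formula \eqref{eq:b} yields
\[y=\bar g-\zeta+\beta_0+\beta_1\psi+O(N^2\eps^2),\]
where $\beta_0=\av{m-1}-(\Gamma-1)/2$ and $\beta_1=-\theta\alpha-(\Gamma-1)$. Note that $\beta_0^2+\beta_1^2\leq C\delta$. Both $x$ and $y$ are $O(N\eps)$, so all terms of third order are $O(N^3\eps^3)=O(\eps^2)$. Also $\cE/N=O(\eps^2)$. Expanding the products and using the definition of $T$, we obtain
\[\av{\nu x^2}=\cE+O(\delta),\qquad\av{\nu y^2}=\cE+O(\delta),\qquad\av{\nu xy}=O(\delta)\ \text{ if }M=N.\]

By conservation and \eqref{eq:bdry}, the sum $\sum_iV_{ik}$ is an affine function of $k$. Hence $\av{Mb'}=b$, which means that $\av{\nu y}=0$ exactly. Next, let $\chi=\av{\nu(\alpha\phi+\kappa\bar f^A)}$. It changes sign under reversal by \eqref{eq:rev}, and
\[\av{\nu x}=\chi+\frac{\kappa}{\av m}\bigl(\av{\bar z\bar f^D}+\av{\zeta\bar f^D}\bigr)=\chi+\cE+O(\delta).\]
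Now (2) follows from $\log(1+t)=t-t^2/2+O(|t|^3)$.
\end{proof}

\section{A central limit theorem for the flux}\label{s:tree}

We now iterate the refinement and follow the boxes that contain a typical point of the graph. The outcome is Proposition~\ref{p:clt}.

\subsection{The tree of boxes}

Let $j_0$ be a large integer and let $J\geq e^{j_0/2}$ be an integer. Limits in this section are taken as $j_0\to\infty$. Put $\gamma_j=j^{-1/100}$ and fix integers $N_j\in[1/\gamma_j,2/\gamma_j]$ for $j_0\leq j<J$. Let $\cC=\{\lfloor i\log i\rfloor:i\geq2\}$. The gaps of $\cC$ near $j$ have length comparable to $\log j$.

The \emph{root} $Q$ is a box whose content has law $\P_{\ell_0,r_0}$, where $\ell_0=j_0r_0$. It belongs to generation $j_0$, and its load is $a_0=a_1=\exp(3\gamma_{j_0})$, $b_0=b_1=1$. Every box of the tree also carries a \emph{clock} $\tau$, and $\tau(Q)=\log j_0$.

A box $R$ of generation $j$ is \emph{active} if
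\[j<J,\qquad K(R)\geq\sqrt j,\qquad\tau(R)\leq2\log j.\]
For an active box take $N=N_j$, so that $K\geq N^{40}$, and
\[M=\begin{cases}N&\text{if }j\notin\cC,\\ N+1&\text{if }j\in\cC\text{ and }\log\theta(R)\leq3\gamma_j,\\ N-1&\text{otherwise.}\end{cases}\]
If $R$ is active and regular, then it is \emph{split}: its children join generation $j+1$, with the loads of Section~\ref{s:one} and with clock $\tau(R)+\cE(R)$. All other boxes are \emph{leaves}.

The choice of $M$ keeps $\theta$ slightly above $1$. Precisely, every box of generation $j$ satisfies
\begin{equation}\label{eq:theta}
\gamma_j\leq\log\theta\leq5\gamma_j.
\end{equation}
To see this, follow $\gamma_j^{-1}\log\theta-3$ along a branch. It starts at $0$. By Lemma~\ref{l:step}(1), as long as it lies in $[-2,2]$, it changes by $O(\gamma_j)$ at a step $j\notin\cC$, and so by $o(1)$ over a gap of $\cC$. At a step $j\in\cC$ it moves by an amount in $[1/3,3/2]$, upwards if it is non-positive and downwards otherwise. Hence it never leaves $[-2,2]$. The bound on $\alpha'$ in the same lemma propagates the hypothesis on $\alpha$. So, by induction, Lemma~\ref{l:step} applies to every split box.

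Choose $t$ uniformly from $\{t:(t,B(t))\in Q\}$. Let $R_j$ be the box of generation $j$ containing $(t,B(t))$, when there is one. Let $\vartheta\leq J$ be the first $j$ for which $R_j$ is not both active and tame.

\begin{proposition}\label{p:clt}
W.h.p.\ we have $\vartheta=J$ and
\begin{equation}\label{eq:mass}
\mu(R_J)=r(R_J)^2\,J\exp\bigl(O(\log^{0.45}J)\bigr).
\end{equation}
Furthermore,
\[\sqrt{\frac2{\log J}}\;\log\biggl(\frac{w(R_J)}{w(Q)}\sqrt{\frac{\mu(Q)}{\mu(R_J)}}\,\biggr)\]
converges in law to a standard normal variable.
\end{proposition}

\subsection{Error estimates}

The load of a box depends on its value of $\ell^+$, so Lemma~\ref{l:T} cannot be applied to the boxes of the tree directly. We show that this conditioning is harmless one generation later.

Let $\cF_j$ be generated by the skeletons of the active boxes of generations less than $j$. It determines which positions occur in generation $j$, and their loads, clocks and values of $\ell$. For $j>j_0$, property (B1) shows that given $\cF_j$ each box of generation $j$ has law $\P_{\ell,r}$ conditioned on $\ell^+$.

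\begin{lemma}\label{l:cond}
Let $\Psi\geq0$ be a measurable function of the content of a box, with mean at most $1$ under every $\P_{\ell,r}$. Let $R$ be an active box of generation $j$, and let $R'$ be its child in a given position. Then
\[\E\bigl(\Psi(R')\one_{\{R\text{ is regular}\}}\,\big|\,\cF_j\bigr)\leq C.\]
\end{lemma}

\begin{proof}
If the column of $R'$ has law $\P_{\ell/M,r}$, then $\E\Psi(R')\leq1$ by Lemma~\ref{l:RK}(3). This settles the case $j=j_0$. For $j>j_0$ it suffices to show that the conditional law of this column has bounded density with respect to $\P_{\ell/M,r}$, on the set of columns compatible with regularity.

By scaling let $r=1$, so that $\ell=K$. Let $v$ be the top local time of the column. By Lemma~\ref{l:RK}, the density is
\[\Pi\bigl(\ell(1-1/M),\ell^+-v\bigr)\big/\,\Pi(\ell,\ell^+).\]
The parent of $R$ is regular, so $d=\sqrt{\ell^+}-\sqrt\ell$ is $O(N^{1/4})$. If $R$ is regular, then $v=\ell^+/M+O(N^{-1/4}\sqrt\ell)$. Hence
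\[d':=\sqrt{\ell^+-v}-\sqrt{\ell(1-1/M)}=d\sqrt{1-1/M}+O(N^{-1/4}).\]
Thus $d^2-d'^2=O(1)$, and \eqref{eq:dens} bounds the density.
\end{proof}

Let $T^*$ be the value of $T$ after reversal of the columns. For $j<\vartheta$ let $\cE_j=\cE(R_j)$ and
\[\delta_j=\eps(R_j)^2\bigl(1+T(R_j)+T^*(R_j)\bigr)+\alpha(R_j)^2+\cE_j\one_{\{j\in\cC\}}.\]
For $j\geq\vartheta$ let $\cE_j=\delta_j=0$.

Along a branch of active boxes, the sum of $\cE$ up to generation $j$ is at most $2\log j+1$. Grouping the generations by the dyadic size of $\log j$, we see that along every such branch
\begin{equation}\label{eq:abel}
\sum_j\frac{\cE}{\log^{5/4}j}\leq\frac{C}{\log^{1/4}j_0},\qquad\text{and hence}\qquad\sum_j\frac{\eps^2}{\log^{1/4}j}\leq\frac{C}{\log^{1/4}j_0}.
\end{equation}

\begin{lemma}\label{l:err}
We have $\P(R_\vartheta\text{ is active})\to0$ and $\E\sum_j\delta_j\log^{-1/4}j\to0$.
\end{lemma}

\begin{proof}
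Let $\cA_j$ be the set of active boxes of generation $j$, and let $v(R)=\ell(R)r(R)/(\ell_0r_0)$. The boxes of one generation with a common bottom level do not overlap in time, and $\E Z_Q(y)=\ell_0$ for all $y$. Hence $\E\sum_{\cA_j}v\leq1$.

A child $R'$ of a split box $R$ has $v(R')\leq2v(R)/(MN)$, and $\eps(R')\leq2\eps(R)$ if it is active. We apply Lemmas~\ref{l:T} and~\ref{l:cond} to $T+T^*$ and to the indicator of not being tame. To make these functions of the content alone, sum them over the three possible values of $M$, and set them to zero when $K<\sqrt{j+1}$. We obtain
\begin{align}
\E\sum_{\cA_{j+1}}v\,\one_{\{\text{not tame}\}}&\leq Cj^{-3},\label{eq:e1}\\
\E\sum_{\cA_{j+1}}v\,\eps^2(T+T^*)&\leq C\,\E\sum_{\cA_j}v\,\eps^2.\label{eq:e2}
\end{align}
For the root, the left sides are $O(j_0^{-3})$ and $O(1/j_0)$ by Lemma~\ref{l:T}.

If all strict ancestors of $R$ are tame, then $\mu(R)/\mu(Q)\leq4v(R)$. This ratio is the probability, given $B$, that $R$ contains the chosen point. So \eqref{eq:e1} gives the first claim.

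A tame box satisfies $v(R)\leq2\mu(R)/(\ell_0r_0)$, and $\E\mu(Q)=\ell_0r_0$. Integrate \eqref{eq:abel} over the times $t$ with $(t,B(t))\in Q$, and use \eqref{eq:e1} for the boxes that are not tame. This gives
\[\sum_j\log^{-1/4}j\ \E\sum_{\cA_j}v\,\eps^2\to0.\]
Together with \eqref{eq:e2}, this handles the first term of $\delta_j$.

By Lemma~\ref{l:step}(2), the mean of the second term of $\delta_{j+1}$ is at most $C$ times the mean of $\eps^2(1+T)+\alpha^2/M^2$ at $R_j$ on $\{j<\vartheta\}$; here we use the explicit formula for $\alpha'$ in its proof. As $\alpha^2/M^2\leq\eps^2$ and $\alpha(Q)=0$, this reduces the second term to the first.

Finally, $K$ changes by a factor $1+o(1)$ over a gap of $\cC$. So if $j<\vartheta$ is an element of $\cC\cap[j_0,J)$ other than the first, then $\cE_j\leq C\sum_i\eps(R_i)^2$, where $i$ runs over the preceding gap. The first element contributes $O(j_0^{-1/2}\log j_0)$. Thus \eqref{eq:abel} handles the third term.
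\end{proof}

\subsection{Two martingales}

\begin{proof}[Proof of Proposition~\ref{p:clt}]
Let $X_j,Y_j,K_j,\tau_j$ be the values of $X,Y,K,\tau$ at $R_{j\wedge\vartheta}$. Let $\cG_j$ be generated by the position of $R_{j\wedge\vartheta}$ in the tree, the arrays of its strict ancestors and, if it is active, its own array \emph{up to reversal of the columns}. These $\sigma$-algebras increase. The event $\{j<\vartheta\}$ and the variables $X_j,Y_j,\cE_j,\delta_j$ are $\cG_j$-measurable.

The probability that a given box contains the chosen point is a function of the arrays of its strict ancestors. Given these arrays, its columns are exchangeable by (B2), because $\ell^+$ and $\mu$ are symmetric functions of the columns. So on $\{j<\vartheta\}$, given $\cG_j$, the two orders of the array of $R_j$ are equally likely. Given the order as well, $R_{j+1}$ is chosen with the weights $\nu$. The term $\chi$ of Lemma~\ref{l:step} therefore cancels. Writing $\Delta X_j=X_{j+1}-X_j$ and $\Delta Y_j=Y_{j+1}-Y_j$, we get
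\begin{equation}\label{eq:mom}
\begin{gathered}
\E(\Delta X_j\,|\,\cG_j)=\cE_j/2+O(\delta_j),\qquad\E((\Delta X_j)^2\,|\,\cG_j)=\cE_j+O(\delta_j),\\
\E(\Delta Y_j\,|\,\cG_j)=\cE_j/2+O(\delta_j),\qquad\E((\Delta Y_j)^2\,|\,\cG_j)=\cE_j+O(\delta_j),\\
\E(\Delta X_j\Delta Y_j\,|\,\cG_j)=O(\delta_j).
\end{gathered}
\end{equation}
For $j\in\cC$ the last estimate follows from the Cauchy--Schwarz inequality and $\cE_j\leq\delta_j$. By Lemma~\ref{l:err}, w.h.p.
\begin{equation}\label{eq:delta}
\sum_{i<j}\delta_i\leq\log^{1/4}j\qquad\text{for all }j.
\end{equation}

\emph{First step: the clock.} Let $\cM$ be the martingale part of $X+Y$, with $\cM_{j_0}=0$. We have $X+Y=\log(\theta\mu/r^2)$, and $\mu\asymp\ell r$ for tame boxes and for their children. So on the event \eqref{eq:delta},
\begin{equation}\label{eq:K}
\log K_j=\tau_j+\cM_j+O(\log^{1/4}j)\qquad(j\leq\vartheta).
\end{equation}
The martingale $\sum_i(\cM_{i+1}-\cM_i)\log^{-3/4}i$ tends to $0$ in $L^2$, by \eqref{eq:mom}, \eqref{eq:abel} and Lemma~\ref{l:err}. Doob's inequality and summation by parts show that w.h.p.\ $|\cM_j|\leq\log^{3/4}j$ for all $j$. For $j<\vartheta$ we have
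\begin{equation}\label{eq:ode}
e^{\tau_{j+1}}-e^{\tau_j}\asymp\frac{e^{\tau_j}}{K_j}\log j,
\end{equation}
and by \eqref{eq:K} the right side is $\exp(O(\log^{3/4}j))$. Summing from $e^{\tau_{j_0}}=j_0$, we find that w.h.p.
\begin{equation}\label{eq:clock}
\tau_j=\log j+O(\log^{3/4}j),\qquad\log K_j=\log j+O(\log^{3/4}j)\qquad(j\leq\vartheta).
\end{equation}
So $R_\vartheta$ satisfies the last two conditions for being active. W.h.p.\ it is not active, by Lemma~\ref{l:err}. Therefore $\vartheta=J$ w.h.p.

\emph{Second step: the mass.} Let $j_1=\lceil J\exp(-\log^{4/5}J)\rceil>j_0$. By \eqref{eq:clock}, w.h.p.\ $\tau_J-\tau_{j_1}\sim\log^{4/5}J$. So the predictable quadratic variation of $\cM$ on $[j_1,J]$ is $O(\log^{4/5}J)$ w.h.p. Stop $\cM$ before this bound is exceeded and apply Doob's inequality. It follows that w.h.p.\ the oscillation of $\cM$ on $[j_1,J]$ is at most $\log^{0.45}J$. By \eqref{eq:K},
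\[\frac{e^{\tau_j}}{K_j}=\frac{e^{\tau_J}}{K_J}\exp\bigl(O(\log^{0.45}J)\bigr)\qquad(j_1\leq j\leq J).\]
Sum \eqref{eq:ode} over $j_1\leq j<J$ and divide by $e^{\tau_J}$. This gives $K_J=J\exp(O(\log^{0.45}J))$, which proves \eqref{eq:mass}.

\emph{Third step: the flux.} Consider $X-Y$ on $[j_0,J]$. Its increments are bounded. By \eqref{eq:mom} and \eqref{eq:delta}, its total drift is $O(\log^{1/4}J)$ w.h.p. Its conditional variances add up to
\[2(\tau_J-\log j_0)+O\Bigl(\sum_j\delta_j\Bigr),\]
which is $(2+o(1))\log J$ w.h.p.\ by \eqref{eq:clock}. By the martingale central limit theorem \cite[Corollary~3.1 and the remarks after it]{HH}, the total increment of $X-Y$ divided by $\sqrt{2\log J}$ is asymptotically standard normal. Since
\[X-Y=\log(ab/\mu)=2\log(w/\sqrt\mu)+O(1),\]
this is the last claim.
\end{proof}

\section{Chains of boxes and the proof of Theorem~\ref{t:chain}}\label{s:chain}

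We first turn the flow into a random chain. A box of generation $J$ is \emph{inner} if it is the center of a $9\times9$ block of children of its parent.

\begin{lemma}\label{l:chain}
For every realization of the tree there is a random chain of inner boxes that contains each inner box $R$ with probability $w(R)/(25w(Q))$.
\end{lemma}

\begin{proof}
We may assume that $Q$ is split. A load defines a function $u$ on the boundary of its box, up to an additive constant. Going up the left and right sides, $u$ increases linearly by $a_0$ and $a_1$. Going right along the bottom and the top, it decreases by $b_0$ and $b_1$, in proportion to local time. By conservation and \eqref{eq:bdry}, the constants for the children of a split box can be chosen so that their functions agree with each other and with that of the parent.

Extend $u$ to each leaf by linear interpolation on vertical segments. At any time, the top value exceeds the bottom value by at least $a_0-b_1=a-b$, which is non-negative by \eqref{eq:theta}. We obtain a continuous function $u$ on $Q$ that is non-increasing in time and non-decreasing in height. For each box $R$ of the tree, $u(R)$ is an interval of length $w(R)$.

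Color each inner box by its position $(i,k)$ modulo $5$. Choose one of the $25$ colors and a point $c\in u(Q)$, uniformly and independently. Select the inner boxes $R$ of that color with $c\in u(R)$. The probabilities are as claimed, and it remains to see that we have selected a chain.

Let $R\neq R'$ be selected, with $w(R')\leq w(R)=w$. Write $u(R)=[u_0,u_0+w]$, so that $u_0$ is the value at the lower right corner of $R$. Then $u(R')\subset[u_0-w,u_0+2w]$. By the coloring, $R'$ avoids the interior of the $9\times9$ block around $R$. Each edge in this block carries flux at least $0.49w$, by Lemma~\ref{l:step}(1).

Suppose that a point of $R'$ is weakly north-west of a point of $R$. Then it is weakly north-west of one of the two vertices lying five edges above, or five edges to the left of, the lower right corner of $R$. So $u\geq u_0+2.45w$ at this point, a contradiction. In the same way, no point of $R'$ is weakly south-east of a point of $R$. As the boxes are connected, one of them lies strictly to the right of and above the other.
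\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:chain}]
Let $j_0=\lceil\log\log(1/r)\rceil$, so that any fixed power of $j_0$ is $e^{o(\sigma)}$. Start with $N_j=\lceil1/\gamma_j\rceil$, and let $J$ be maximal with $r\prod_{j_0\leq j<J}N_j\leq j_0^{-2}$. Then $J\log J\asymp\log(1/r)$, so
\[J=\log(1/r)\,e^{o(\sigma)},\qquad\tfrac12\log J\sim\sigma^2.\]
Within the allowed ranges of the $N_j$, the product can be increased by a factor of at least $(3/2)^{J-j_0}$. Raising the $N_j$ one unit at a time, we can therefore arrange that
\[r_0:=r\prod_{j_0\leq j<J}N_j\in[j_0^{-2},2j_0^{-2}].\]
Let $\ell_0=j_0r_0$, which tends to $0$. Boxes of generation $J$ now have height $r$.

For $k\in\Z$ let $t_{k,0}$ be the hitting time of $kr_0$. For $i\geq1$ let $t_{k,i}$ be the time at which $L^{kr_0}$ reaches $i\ell_0$. Let $\cQ$ be the family of boxes
\[[t_{k,i},t_{k,i+1}]\times[kr_0,(k+1)r_0]\qquad\text{with }t_{k,i}<1.\]
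We have $|\cQ|=\sum_k\lceil L_1^{kr_0}/\ell_0\rceil$, the expected number of visited levels $kr_0$ is $O(1/r_0)$, and $r_0\sum_k\E L_1^{kr_0}\to1$. Hence $\ell_0r_0\E|\cQ|\to1$. In particular $|\cQ|\leq j_0^4$ w.h.p.

By the strong Markov property, the content of the box $(k,i)$ has law $\P_{\ell_0,r_0}$ and is independent of $\{t_{k,i}<1\}$. Consider the measure $\P\times\Leb$ on the pairs $(B,t)$ for which $(t,B(t))$ lies in a box of $\cQ$. Map such a pair to the content of that box, marked at $t$. The image measure has density $\mu(Q)\,\E|\cQ|$ with respect to the law of the marked root of Section~\ref{s:tree}. This density tends to $1$ in $L^2$, because $\mu(Q)/(\ell_0r_0)$ has mean $1$ and variance $O(1/j_0)$.

Discard from $\cQ$ the boxes with $t_{k,i+1}>1$. There is at most one for each visited level, so their expected total mass is at most
\[2\ell_0r_0\cdot O(1/r_0)+\E|\cQ|\cdot\E\bigl(\mu(Q)\one_{\{\mu(Q)>2\ell_0r_0\}}\bigr)=o(1).\]
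Thus w.h.p.\ $(U,B(U))$ lies in a remaining box, and the law of its marked content is within $o(1)$ in total variation of that in Section~\ref{s:tree}.

Grow the tree from each remaining box. Let $\cB$ consist of the inner boxes that satisfy \eqref{eq:mass}. Then (1) holds. To define the chain, choose a root uniformly, sample the chain of Lemma~\ref{l:chain} in it, and keep the boxes that belong to $\cB$. The non-inner children of a tame box carry a fraction $O(1/N)$ of its mass. So by Proposition~\ref{p:clt}, w.h.p.\ $(U,B(U))$ lies in a box $R_J\in\cB$, and
\[p(U)=\frac{w(R_J)}{w(Q)}\,e^{o(\sigma)},\qquad\sqrt{\frac{\mu(R_J)}{\mu(Q)}}=r\sqrt{\log(1/r)}\;e^{o(\sigma)}.\]
The central limit theorem in the same proposition now gives (2).
\end{proof}

\section{Restrictions of Brownian motion}\label{s:BM}

\begin{proof}[Proof of Theorem~\ref{t:BM}]
A chain of boxes of height $r$ lies in an $r$-tube. Taking $k$ conditionally independent chains from Theorem~\ref{t:chain}, we get
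\[\E C_r(k)\geq\E\bigl(1-e^{-kp(U)}\bigr)\to\Phi(x).\]
Fix $m$ and cut $[0,1]$ into $m$ equal intervals. By scaling, $C_r(k)$ is at least the average of $m$ independent copies of $C_{r\sqrt m}(\lfloor k/m\rfloor)$. The bound above applies to these with the same $x$. Since they lie in $[0,1]$ and $m$ is arbitrary, Chebyshev's inequality shows that for every $\eta>0$, w.h.p.
\begin{equation}\label{eq:low}
C_r(k)\geq\Phi(x)-\eta.
\end{equation}

For the upper bound let $l=\lceil r^{-1}(\log(1/r))^{-1/2}e^{-(x+\eta)\sigma}\rceil$. Take $l$ conditionally independent chains for $-B$ and reflect them. These decreasing chains cover the graph of $B$ over a set of expected measure at least $\Phi(-x-\eta)-o(1)$. An $r$-tube meets at most four boxes of a decreasing chain. So the times covered both by these chains and by any $k$ tubes have measure at most
\[4kl\,r^2\log(1/r)\,e^{o(\sigma)}=e^{-\eta\sigma+o(\sigma)}\to0.\]
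Hence $\limsup\E C_r(k)\leq\Phi(x+\eta)$ for every $\eta>0$. Together with \eqref{eq:low}, this implies convergence in probability.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:BM}]
Let $k(r)=\lceil r^{-1}(\log(1/r))^{-1/4}\rceil$. Then $rk(r)\to0$, and $C_r(k(r))\to1$ in probability by Theorem~\ref{t:BM}. By the Borel--Cantelli lemma there is a sequence $r_j\to0$ with the following property. Almost surely, for all large $j$, some $k(r_j)$ many $r_j$-tubes cover the graph over a set $F_j$ of measure at least $1-2^{-j}$. The set $F^+=\liminf F_j$ has measure one.

Let $B$ be non-increasing on a set $A\subset\bigcap_{j\geq i}F_j$. The image of the part of $A$ covered by one $r_j$-tube has diameter at most $2r_j$. So $B(A)$ has outer measure at most $2r_jk(r_j)$ for all large $j$, and it is null. By countable additivity this extends to all $A\subset F^+$ on which $B$ is non-increasing. Let $F$ be the intersection of $F^+$ with the corresponding set for $-B$.
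\end{proof}

\section{Random walks and the proof of Theorem~\ref{t:walk}}\label{s:walk}

It remains to transfer the chains to the walk. From now on, constants may depend on the step distribution. Let $\sigma=\sigma(n)$.

\begin{lemma}\label{l:sub}
For a walk as in Theorem~\ref{t:walk} there is a random subsequence of $S_1,\dots,S_n$ of each of the following types:
\begin{itemize}
\item strictly increasing, with $\pi_n=n^{-1/2}$, under Cram\'er's condition;
\item non-decreasing, with $\pi_n=(n/\log n)^{-1/2}$, for integer steps;
\item strictly increasing, with $\pi_n=(n\log n)^{-1/2}$, for integer steps.
\end{itemize}
Here $\pi_n$ has the following meaning. Given a Brownian motion in which $S$ is embedded, and a uniform index $i\in\{1,\dots,n\}$, the subsequence contains $i$ with probability at least $\pi_ne^{\sigma\Xi_n}$, where $\Xi_n$ converges in law to a standard normal variable.
\end{lemma}

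\begin{proof}
Scale the steps to have variance $1$. By the Skorokhod embedding \cite[Section~5.3]{MP} we may assume that $S_i=B(t_i)$, where the $t_i$ are stopping times with i.i.d.\ increments of mean $1$. Let $\rho=\log\log n$. Apply Theorem~\ref{t:chain} with $r=\rho/\sqrt n$, rescaled to the time interval $[0,n]$. The boxes have height $\rho=e^{o(\sigma)}$ and mass $e^{o(\sigma)}\log n$. Let $p(R)$ be the probability that the chain contains $R$. We say that an index $i\leq n$ is \emph{in} $R$ if $(t_i,S_i)$ is an interior point of $R$, and we let $n(R)$ be the number of such indices.

We claim that
\begin{equation}\label{eq:count}
\frac1n\sum_{R\in\cB}|n(R)-\mu(R)|\to0\quad\text{in probability.}
\end{equation}
Fix a small $\eta>0$ and then a large integer $q$. Call an interval $[t_{(i-1)q},t_{iq}]$ with $iq\leq n$ \emph{clean} if it lies in $[0,n]$, its length is within $\eta q$ of $q$, and $B$ avoids $\rho\Z$ on it. As $\rho\to\infty$, the times in $[0,n]$ within distance $2q$ of a visit to $\rho\Z$ have expected measure $o(n)$. With the law of large numbers, this shows that w.h.p.\ the clean intervals account for all but $O(\eta n)$ of the indices and of the time in $[0,n]$. At both ends of a box, $B$ is at or below its bottom level. So the graph over a clean interval either lies in the interior of one box or misses all boxes. This proves \eqref{eq:count}.

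Discard the boxes with $n(R)>2\mu(R)$. By \eqref{eq:count} and Theorem~\ref{t:chain}, a uniform index is w.h.p.\ in a remaining box $R$, and
\[\sigma^{-1}\log\bigl(p(R)\sqrt{n/\log n}\bigr)\]
is asymptotically standard normal. We sample a chain and then choose indices inside each of its boxes.

\emph{Integer steps.} The walk takes $O(\rho)$ values in a box. Choose one of them uniformly and keep all indices in the box with that value. This gives the non-decreasing subsequence. For the strictly increasing one, keep one uniformly chosen index in each box, and use that $n(R)\leq e^{o(\sigma)}\log n$.

\emph{Cram\'er's condition.} Let $h=\lfloor\log n\rfloor$ and divide the indices into consecutive blocks of length $h$. A \emph{piece} is the set of indices of one block that are in one box. It is \emph{heavy} if it has at least $\sqrt h$ elements.

The boxes in one strip of height $\rho$ are ordered in time. So the number of non-empty pieces in a strip is at most the number of its boxes plus the number of blocks that visit it. Altogether there are at most $e^{o(\sigma)}n/h$ boxes, and a block visits $O(\sqrt h/\rho)$ strips on average. Hence the expected number of indices in pieces that are not heavy is at most
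\[\sqrt h\,\Bigl(e^{o(\sigma)}\frac nh+C\frac nh\cdot\frac{\sqrt h}{\rho}\Bigr)=o(n).\]

In each box, number the heavy pieces in order of time. There are at most $e^{o(\sigma)}\sqrt h$ of them. Divide the vertical side of the box into $\lceil\rho\sqrt h\rceil$ equal half-open intervals, numbered upwards. Let the \emph{cell} $(a,b)$ consist of the indices in the $a$th heavy piece whose values lie in the $b$th interval. Choose uniformly one of the at most $e^{o(\sigma)}\sqrt h$ diagonals $b-a=\text{const}$, and keep one uniformly chosen index from each of its non-empty cells. The result is strictly increasing. An index $i$ in a heavy piece of $R$ is kept with probability at least $p(R)h^{-1/2}e^{-o(\sigma)}/c_i$, where
\[c_i=\bigl|\{i':|i'-i|<h,\ |S_{i'}-S_i|\leq h^{-1/2}\}\bigr|.\]

It remains to check that $\E c_i=O(1)$. Let $\varphi$ be the characteristic function of a step. Near $0$ we have $|\varphi(u)|\leq e^{-u^2/4}$, and elsewhere $|\varphi|$ is bounded away from $1$ by Cram\'er's condition. Esseen's concentration inequality \cite[Lemma~1.16]{P} gives
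\[\P(|S_j|\leq h^{-1/2})\leq\frac{C}{\sqrt h}\int_{-\sqrt h}^{\sqrt h}|\varphi(u)|^j\,du\leq\frac{C}{\sqrt{hj}}+Ce^{-cj}.\]
The sum of the right side over $1\leq j<h$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:walk}]
Take the first subsequence of Lemma~\ref{l:sub} in case (1), and the second one in case (2). In both cases $k\pi_n=e^{(x+o(1))\sigma}$. So $k$ conditionally independent samples show that $\liminf\E G_k(n)/n\geq\Phi(x)$. For fixed $m$, the variable $G_k(n)$ is at least a sum of $m$ independent copies of $G_{\lfloor k/m\rfloor}(\lfloor n/m\rfloor)$. As in the proof of \eqref{eq:low}, for every $\eta>0$ we obtain $G_k(n)/n\geq\Phi(x)-\eta$ w.h.p.

Let $G'_l(n)$ be the largest size of a union of $l$ strictly decreasing subsequences, and let $l=\lceil(n/k)e^{-\eta\sigma}\rceil$. Apply Lemma~\ref{l:sub} to $-S$, now with the first subsequence in case (1) and the third one in case (2). In both cases $l\pi_n=e^{(-x-\eta+o(1))\sigma}$. So the same argument gives $G'_l(n)/n\geq\Phi(-x-\eta)-\eta$ w.h.p.

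A non-decreasing and a strictly decreasing subsequence share at most one term. Hence
\[G_k(n)+G'_l(n)\leq n+kl=n+o(n),\]
and $G_k(n)/n\leq\Phi(x+\eta)+2\eta$ w.h.p. Since $\eta$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:walk}]
Let $k_n$ be $\sqrt n$ or $\sqrt{n/\log n}$, according to the case. As $G_k$ is monotone in $k$ and $\Phi$ is continuous, Theorem~\ref{t:walk} implies that
\[\sup_{k\geq1}\bigl|G_k(n)/n-\Phi\bigl(\sigma^{-1}\log(k/k_n)\bigr)\bigr|\to0\quad\text{in probability.}\]
Now (1) follows from $k\lambda_k\leq2(G_k(n)-G_{\lfloor k/2\rfloor}(n))$.

For (2) let $k=\lceil\sqrt n/\sigma\rceil$. For integer steps, $G_k(n)=n-o(n)$ w.h.p. Under Cram\'er's condition, the previous proof shows that w.h.p.\ both $G_k(n)$ and $G'_k(n)$ are at least $n/2-o(n)$, and the two unions share at most $k^2=o(n)$ terms. In either case $2k$ monotone subsequences cover all but $o(n)$ terms. By repeated use of the Erd\H{o}s--Szekeres theorem, any sequence of length $m$ is a union of $O(\sqrt m)$ monotone subsequences. We apply this to the remaining terms.
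\end{proof}

\begin{thebibliography}{99}

\bibitem{AKT} M.~Ajtai, J.~Koml\'os, G.~Tusn\'ady, On optimal matchings, \emph{Combinatorica} \textbf{4} (1984).

\bibitem{AST} L.~Ambrosio, F.~Stra, D.~Trevisan, A PDE approach to a 2-dimensional matching problem, \emph{Probab. Theory Related Fields} \textbf{173} (2019).

\bibitem{ABMP} O.~Angel, R.~Balka, A.~M\'ath\'e, Y.~Peres, Restrictions of H\"older continuous functions, arXiv:1504.04789.

\bibitem{ABP} O.~Angel, R.~Balka, Y.~Peres, Increasing subsequences of random walks, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{163} (2017).

\bibitem{BP} R.~Balka, Y.~Peres, Restrictions of Brownian motion, \emph{C. R. Math. Acad. Sci. Paris} \textbf{352} (2014).

\bibitem{Bi} P.~Biane, Approximate factorization and concentration for characters of symmetric groups, \emph{Internat. Math. Res. Notices} (2001).

\bibitem{CLPS} S.~Caracciolo, C.~Lucibello, G.~Parisi, G.~Sicuro, Scaling hypothesis for the Euclidean bipartite matching problem, \emph{Phys. Rev. E} \textbf{90} (2014).

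\bibitem{CKLMS} I.~Csisz\'ar, J.~K\"orner, L.~Lov\'asz, K.~Marton, G.~Simonyi, Entropy splitting for antiblocking corners and perfect graphs, \emph{Combinatorica} \textbf{10} (1990).

\bibitem{D} V.~Dubach, Increasing subsequences of linear size in random permutations and the Robinson--Schensted tableaux of permutons, arXiv:2307.05768.

\bibitem{G} C.~Greene, An extension of Schensted's theorem, \emph{Adv. Math.} \textbf{14} (1974).

\bibitem{HH} P.~Hall, C.~C.~Heyde, \emph{Martingale limit theory and its application}, Academic Press, 1980.

\bibitem{KK} J.-P.~Kahane, Y.~Katznelson, Restrictions of continuous functions, \emph{Israel J. Math.} \textbf{174} (2009).

\bibitem{LS} B.~F.~Logan, L.~A.~Shepp, A variational problem for random Young tableaux, \emph{Adv. Math.} \textbf{26} (1977).

\bibitem{M} A.~M\'ath\'e, Measurable functions are of bounded variation on a set of Hausdorff dimension $1/2$, \emph{Bull. Lond. Math. Soc.} \textbf{45} (2013).

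\bibitem{MSH} J.~R.~G.~Mendon\c{c}a, H.~Schawe, A.~K.~Hartmann, Asymptotic behavior of the length of the longest increasing subsequences of random walks, \emph{Phys. Rev. E} \textbf{101} (2020), 032102.

\bibitem{MP} P.~M\"orters, Y.~Peres, \emph{Brownian motion}, Cambridge University Press, 2010.

\bibitem{PP} R.~Pemantle, Y.~Peres, Non-universality for longest increasing subsequence of a random walk, arXiv:1602.02207.

\bibitem{P} V.~V.~Petrov, \emph{Limit theorems of probability theory}, Oxford University Press, 1995.

\bibitem{RY} D.~Revuz, M.~Yor, \emph{Continuous martingales and Brownian motion}, third edition, Springer, 1999.

\bibitem{Sj} J.~Sj\"ostrand, Monotone subsequences in locally uniform random permutations, \emph{Ann. Probab.} \textbf{51} (2023).

\bibitem{VK} A.~M.~Vershik, S.~V.~Kerov, Asymptotics of the Plancherel measure of the symmetric group and the limiting form of Young tableaux, \emph{Dokl. Akad. Nauk SSSR} \textbf{233} (1977).

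\bibitem{W} J.~B.~Walsh, Excursions and local time, \emph{Ast\'erisque} \textbf{52--53} (1978).

\end{thebibliography}

\end{document}
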